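# The congestion–dilation tradeoff in oblivious routing

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $h$-hop oblivious routing fixes a distribution over paths for each pair of vertices. On every demand, it must compete in congestion with the best routing that uses paths of at most $h$ hops. We show that every undirected $n$-vertex network has such a routing with competitive ratio $O(\log n)$ and paths of $O(h\log^2 n)$ hops. The best previous bounds were $\tilde O(\log^2 n)$ and $h\cdot\tilde O(\log^5 n)$. The new competitive ratio is optimal. We also prove that the exponent $2$ in the path length is optimal: any polylogarithmic ratio requires paths of $\Omega(h\log^2 n/(\log\log n)^3)$ hops. More generally, for ratio $\alpha\ge(\log n)^{1+\delta}$, the optimal hop stretch is $\kappa^2$ up to a factor $O(\log\kappa)$, where $\kappa=\log n/\log\alpha$.

## 1. Introduction

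### 1.1 The problem

A *network* is a simple undirected graph $G=(V,E)$ on $n\ge2$ vertices, with capacities $c_e>0$ and lengths $\ell_e>0$. Hop constraints are the case $\ell\equiv1$. Fix $h>0$.

An *$h$-flow* $f$ assigns nonnegative weights to oriented simple paths of length at most $h$ with distinct endpoints. It is *feasible* if $\sum_{P\ni e}f(P)\le c_e$ for every edge $e$. Its demand $D_f(s,t)$ is the total weight of its $s$–$t$ paths.

An *oblivious routing* $R$ specifies a distribution $R_{s,t}$ over $s$–$t$ walks for every ordered pair $s\ne t$ at distance at most $h$. Put
$$\operatorname{load}_R(f,e)=\sum_{s,t}D_f(s,t)\;\mathbb E_{Q\sim R_{s,t}}[\text{number of traversals of }e\text{ by }Q].$$

- $R$ is *$\alpha$-competitive* if $\operatorname{load}_R(f,e)\le\alpha c_e$ for every feasible $h$-flow $f$ and every edge $e$.
- $R$ has *stretch* $\beta$ if every walk it uses has length at most $\beta h$.

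Erasing loops turns the walks into simple paths without increasing any load or length. The problem is to determine which pairs $(\alpha,\beta)$ are achievable in all networks.

### 1.2 Previous results

Without a length constraint, Räcke [R08] obtained $\alpha=O(\log n)$. This is optimal already on grids [BL97, MMVW97]. His paths can be very long, whereas the time needed to deliver packets is governed by congestion plus dilation [LMR94]. Controlling both obliviously was raised as an open problem by Aspnes et al. [A+06].

Ghaffari, Haeupler and Zuzic [GHZ21] formulated the hop-constrained problem and gave the first polylogarithmic bounds. Haeupler, Räcke and Ghaffari [HRG22] gave fast constructions with subpolynomial losses. The best bounds I know of are in the preprint [TwB26, §6.3].

| | competitive ratio | stretch | capacities |
|---|---|---|---|
| [GHZ21] | $O(\log^2n\cdot\log^2(h\log n))$ | $O(\log^7n)$ | polynomially bounded |
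| [TwB26] | $\tilde O(\log^2n)$ | $\tilde O(\log^5n)$ | polynomially bounded |
| **Theorem 1** | $O(\log n)$ | $O(\log^2n)$ | arbitrary |
| **Theorem 2** | any $\operatorname{polylog}n$ | needs $\Omega\big(\log^2n/(\log\log n)^3\big)$ | unit |

I know of no earlier superlogarithmic lower bound on the stretch of arbitrary $h$-hop oblivious routings.

### 1.3 New results

**Theorem 1.** For every network, every $h>0$ and every integer $k\ge1$, there is an oblivious routing with competitive ratio $O(k\,n^{13/k})$ and stretch $O(k^2)$. It can be constructed and sampled in time polynomial in the input size and $k$. In particular, $k=\lceil\log_2n\rceil$ gives ratio $O(\log n)$ and stretch $O(\log^2n)$.

The ratio $O(\log n)$ is optimal, since for $\ell\equiv1$ and $h=n$ the problem is ordinary oblivious routing.

**Theorem 2.** There is a constant $\kappa_0$ such that the following holds whenever $\alpha\ge2$ and $\kappa:=\log n/\log\alpha\ge\kappa_0$. There are a network with at most $n$ vertices, unit capacities and unit lengths, and a bound $h$, for which every $\alpha$-competitive oblivious routing has stretch $\Omega(\kappa^2/\log\kappa)$. In fact, some pair has *expected* route length $\Omega(h\kappa^2/\log\kappa)$.

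Let $\beta^*(n,\alpha)$ be the best stretch that can be guaranteed with ratio $\alpha$, over all $h$ and all networks with at most $n$ vertices.

**Corollary 3.** For large $n$:

1. For a sufficiently large constant $C$,
$$\Omega\big(\log^2n/(\log\log n)^3\big)\le\beta^*(n,C\log n)\le O(\log^2n).$$
2. For fixed $\delta>0$ and $(\log n)^{1+\delta}\le\alpha\le n^{1/\kappa_0}$,
$$\Omega(\kappa^2/\log\kappa)\le\beta^*(n,\alpha)\le O_\delta(\kappa^2).$$
3. The best guarantee on $\max\{\alpha,\beta\}$ lies between $\Omega\big(\log^2n/(\log\log n)^3\big)$ and $O\big(\log^2n/(\log\log n)^2\big)$.

*Proof.* Part 1 and the lower bound in part 2 are immediate from the theorems. For the upper bound in part 2, take $k=\lceil26(1+\delta)\kappa/\delta\rceil$. Then $n^{13/k}\le\alpha^{\delta/(2+2\delta)}$ and $k=O_\delta(\log n)=O_\delta(\alpha^{1/(1+\delta)})$, so the ratio in Theorem 1 is $o(\alpha)$. Part 3 follows from part 2, using $\alpha=\log^{3/2}n$ for the upper bound and $\alpha=\log^2n$ for the lower bound. ∎

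The lower-order gaps in the stretch shown in Corollary 3 remain open.

### 1.4 Ideas and credit

The upper bound starts from the key idea of Filtser's hop-constrained clan embeddings [F21]. One lets clusters overlap, so that a vertex has several copies, and pays for each scale by the local growth of volume. The payments telescope over scales despite the hop constraint. Minimax then turns an average guarantee into a pointwise one.

That paper does not study congestion. It notes that the reduction of [GHZ21] needs inclusion probability $1-1/\operatorname{poly}(n)$, a regime in which its own embeddings have large distortion. We bypass that reduction. Each vertex gets a *fractional clan* at each scale, which is a smooth distribution over centers. Smoothness bounds the loads of all feasible demands at once, and telescoping makes their total price logarithmic.

Several other ingredients have antecedents:

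- Metrics that mix length and price come from [HHZ21].
- Telescoping of local growth goes back to [FRT04, MN07].
- Exponential distance weights appear in [MPX13, HRG22].
- Routing through random centers at successive scales is used in $\ell_1$-oblivious routing [RGHZL22].
- The final averaging follows [R08].

The lower bound uses a new construction with about $\kappa/\log\kappa$ layers of bottlenecks. To be competitive, a route must make a fresh detour of length $\Omega(\kappa h)$ at a constant fraction of these layers, on average.

## 2. The upper bound

Treat connected components separately, and scale lengths so that $h=1$. Let $B=\lceil n^{1/k}\rceil$. Then $2\le B\le2n^{1/k}$ and $B^k\ge n$. Put
$$\alpha_0=50B^{13}k,\qquad\beta_0=2(k+1)(2k+11).$$

**Proposition 4.** For every price vector $p\in\mathbb R^E_{>0}$, there are an oblivious routing $R$ of stretch $\beta_0$ and a vector $M\in\mathbb R^E_{\ge0}$ such that:

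1. $\operatorname{load}_R(f,e)\le M_e$ for every feasible $h$-flow $f$ and every edge $e$;
2. $\sum_ep_eM_e\le\alpha_0\sum_ep_ec_e$.

It is essential that $M$ does not depend on $f$. We prove the proposition in §§2.1–2.3 and deduce Theorem 1 in §2.4. For a walk $Q$, write $p(Q)$ and $\ell(Q)$ for its total price and length.

### 2.1 Fractional clans

For $j\in\mathbb Z$, let $d_j$ be the shortest-path metric for the edge weights $\ell_e+p_e/B^j$. Note that $d_{j+1}\le d_j$. Fix a $d_j$-shortest path $P_j(v,u)$ for all $v,u$. Its length is at most $d_j(v,u)$. Define
$$Z_j(v)=\sum_{u\in V}B^{-d_j(v,u)},\qquad \pi_j(v,u)=\frac{B^{-d_j(v,u)}}{Z_j(v)},\qquad A_j(v)=\sum_u\pi_j(v,u)\frac{p(P_j(v,u))}{B^j}.$$
The distribution $\pi_j(v,\cdot)$ is the fractional clan of $v$ at scale $j$. The quantity $Z_j(v)\in[1,n]$ is a smoothed ball volume, and $A_j(v)$ is the normalized price of reaching a random center.

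**Lemma 5.**

(a) If $d_j(x,v)\le2$, then $\pi_j(x,u)\le B^4\pi_j(v,u)$ for all $u$.

(b) The distribution $\pi_j(v,\cdot)$ gives mass at least $1/2$ to $\{u:d_j(v,u)\le k+1\}$.

(c) $\sum_{j\in\mathbb Z}A_j(v)\le2k$ for every $v$.

*Proof.* (a) By the triangle inequality, replacing $x$ by $v$ changes the numerator and the denominator by a factor of at most $B^2$ each.

(b) The remaining vertices have total mass at most $nB^{-k-1}\le1/2$.

(c) Evaluating the path $P_j(v,u)$ at scale $j+1$, and using $B\ge 2$, gives
$$d_{j+1}(v,u)\le d_j(v,u)-\frac{p(P_j(v,u))}{2B^j}.$$
By Jensen's inequality,
$$\frac{Z_{j+1}(v)}{Z_j(v)}\ge\sum_u\pi_j(v,u)\,B^{\,p(P_j(v,u))/(2B^j)}\ge B^{A_j(v)/2}.$$
Take logarithms and sum over any interval of scales. Since $1\le Z_j(v)\le n$, the sum of the $A_j(v)$ is at most $2\log_Bn\le2k$. ∎

Let $\hat\pi_j(v,\cdot)$ be $\pi_j(v,\cdot)$ conditioned on the set in (b). Then $\hat\pi_j\le2\pi_j$.

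### 2.2 The routing

Routes are assembled from two kinds of *pieces*.

**Access paths.** For each triple $a=(j,x,u)$ with $d_j(x,u)\le k+1$, there is an access path $Q_a=P_j(x,u)$.

**Links.** Call $v$ a *witness* for a triple $a=(j,u,u')$ if
$$d_j(v,u)\le k+5\quad\text{and}\quad d_{j+1}(v,u')\le k+5.$$
A witness defines a $u$–$u'$ walk: the reverse of $P_j(v,u)$, followed by $P_{j+1}(v,u')$. If $a$ has a witness, the link $Q_a$ is the walk of least price among these. Thus $\ell(Q_a)\le2k+10$, and
$$p(Q_a)\le p(P_j(v,u))+p(P_{j+1}(v,u'))\quad\text{for every witness }v.\tag{1}$$

Now let $s\ne t$ be at $\ell$-distance at most $1$. Let $J=J(s,t)$ be the least integer with $d_J(s,t)\le2$. It exists because $d_j(s,t)$ tends to the $\ell$-distance as $j\to\infty$ and to infinity as $j\to-\infty$. Since $d_{J-1}(s,t)>2$,
$$p(P)>B^{J-1}\quad\text{for every }s\text{–}t\text{ path }P\text{ with }\ell(P)\le1.\tag{2}$$

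Put $j_0=J-k-1$. Make the following choices independently.

- For $x\in\{s,t\}$ and $j_0\le j<J$, sample $u^x_j\sim\hat\pi_j(x,\cdot)$.
- Sample one common center $u^s_J=u^t_J\sim\hat\pi_J(s,\cdot)$.

The *half-route* of $x\in\{s,t\}$ follows the access path $(j_0,x,u^x_{j_0})$ and then the links $(j,u^x_j,u^x_{j+1})$ for $j=j_0,\dots,J-1$. We always have
$$d_j(x,u^x_j)\le k+3,\tag{3}$$
so $x$ is a witness for these triples and the links exist.

The route is the half-route of $s$ followed by the reversed half-route of $t$. Its length is at most
$$2\big[(k+1)+(k+1)(2k+10)\big]=\beta_0.$$

From now on, keep only the pieces at scales used by some pair. There are $O(n^2k)$ such scales.

### 2.3 Bounding the loads

Put
$$W=\sum_ep_ec_e,\qquad w(v)=\sum_{e\ni v}p_ec_e,$$
so that $\sum_vw(v)=2W$.

Fix a feasible $h$-flow $f$. The *traffic* of a piece is the expected number of half-routes that use it, weighted by the demand $D_f$. We bound the traffic of each piece $a$ by a number $U_a$ that does not depend on $f$.

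For a link $a=(j,u,u')$, define
$$\varphi_a(v)=\pi_j(v,u)\,\pi_{j+1}(v,u')\cdot\mathbf 1[v\text{ is a witness for }a].$$

**Lemma 6.** The traffic of a link $a=(j,u,u')$ is at most
$$U_a:=8B^{12-j}\sum_vw(v)\varphi_a(v).$$

*Proof.* Let $P$ be an $s$–$t$ path of $f$, and let $x\in\{s,t\}$. Let $\theta$ be the probability that the half-route of $x$, for the pair $(s,t)$, uses $a$. We claim that
$$\theta\le4B^{12-j}\sum_{e\in P}p_e\sum_{v\in e}\varphi_a(v).\tag{4}$$

Assume $\theta>0$, so that $j\le J(s,t)-1$. By independence,
$$\theta\le4B^4\,\pi_j(x,u)\,\pi_{j+1}(x,u').$$
The factor $B^4$ comes from Lemma 5(a). It covers the case in which $x=t$ and $u'$ is the common center.

Suppose that $d_j(x,v)\le2$. Then also $d_{j+1}(x,v)\le2$, and by (3) the vertex $v$ is a witness for $a$. Two more applications of Lemma 5(a) give
$$\theta\le4B^{12}\varphi_a(v).\tag{5}$$

By (2), $p(P)>B^j$. Traverse $P$ from $x$ and take the shortest prefix of price at least $B^j$. For an edge $e$ of this prefix, let $v_e$ be the endpoint reached first. The subpath from $x$ to $v_e$ has length at most $1$ and price less than $B^j$. Hence $d_j(x,v_e)\le2$, and (5) holds for $v_e$. Multiply (5) by $p_e/B^j$ and sum over the prefix. The multipliers sum to at least $1$, which proves (4).

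Finally, multiply (4) by $f(P)$, sum over all $P$ and both choices of $x$, and use $\sum_{P\ni e}f(P)\le c_e$. ∎

By (1), for every $v$ and $j$,
$$\sum_{\text{links }a\text{ at scale }j}\varphi_a(v)\,p(Q_a)\le B^jA_j(v)+B^{j+1}A_{j+1}(v).$$
Lemma 5(c) therefore gives
$$\sum_{\text{links }a}U_a\,p(Q_a)\le8B^{12}\sum_vw(v)\sum_j\big(A_j(v)+BA_{j+1}(v)\big)\le32B^{12}(1+B)kW\le48B^{13}kW.\tag{6}$$

Next consider an access path $a=(j,x,u)$. It is used only by pairs that have $x$ as an endpoint and satisfy $J=j+k+1$. By (2), every path of $f$ serving such a pair has price greater than $B^{j+k}\ge nB^j$. Feasibility gives $\sum_Pf(P)p(P)\le W$, so these pairs have total demand at most $W/(nB^j)$. The traffic of $a$ is thus at most
$$U_a:=\frac{2W}{nB^j}\,\pi_j(x,u).$$
By Lemma 5(c) again,
$$\sum_{\text{access paths }a}U_a\,p(Q_a)\le\frac{2W}n\sum_x\sum_jA_j(x)\le4kW.\tag{7}$$

Define
$$M_e=\sum_{\text{pieces }a}U_a\cdot(\text{number of traversals of }e\text{ by }Q_a).$$
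The traffic bounds give part 1 of Proposition 4. Adding (6) and (7) gives part 2. ∎

### 2.4 Proof of Theorem 1

Let $m=|E|$ and $H=\lceil\ln(2m)\rceil$. Start with $S=0$ and $y_e=0$ for all $e$. While $\alpha_0S<H$, do the following.

1. Apply Proposition 4 with $p_e=2^{\lfloor y_e\rfloor}/c_e$, obtaining $R$ and $M$.
2. Set $\eta=1/\max\{\alpha_0,\max_eM_e/c_e\}$, and record $R$ with weight $\eta$.
3. Increase $S$ by $\eta$, and increase each $y_e$ by $\eta M_e/c_e$.

Let $\Phi=\sum_e2^{y_e}$. Since $2^z\le1+z$ on $[0,1]$, one iteration increases $\Phi$ by at most
$$\eta\sum_e2^{y_e}\frac{M_e}{c_e}\le2\eta\sum_ep_eM_e\le2\eta\alpha_0\Phi.$$
Hence $\Phi\le m\exp(2\alpha_0S)$ throughout.

We always have $\alpha_0S\le H+1$, so $y_e=O(H)$. Each iteration increases either $\alpha_0S$ or some $y_e$ by exactly $1$. The process therefore stops after $O(mH)$ iterations.

At the end, $m\le\exp(\alpha_0S)$. Thus $2^{y_e}\le\exp(3\alpha_0S)$, and $y_e\le5\alpha_0S$.

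The final routing chooses a recorded routing with probability $\eta/S$ and samples a route from it. It has stretch $\beta_0=O(k^2)$. For every feasible $h$-flow, its load on $e$ is at most $c_ey_e/S\le5\alpha_0c_e$. Since $5\alpha_0=O(k\,n^{13/k})$, the bounds of Theorem 1 follow.

Each iteration needs only shortest-path computations at polynomially many scales and explicit sums over the pieces. The algorithm needs $\pi_j(v,u)$ only when $d_j(v,u)\le k+5$, and such values are at least $B^{-k-5}/n$. Each traffic bound involves at most two sampled centers. Constant-factor rational approximations to the sampling probabilities, with the $U_a$ rounded up accordingly, therefore change only the constant in $\alpha_0$. So the construction takes polynomial time. ∎

## 3. The lower bound

The network is a tree of copies of a product space, and requests travel from the leaves to the root. Each tree edge carries a label, which is a set of coordinates that cannot change below that edge.

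One family of demands forces a route, at every level, to be far from its starting point in many coordinates. A second family prevents the choice of these coordinates from depending much on the labels below. So after almost every step upward, with constant probability, the route must move far in a coordinate that has only just become free.

Fix an integer $g\ge2$ and put
$$q=2^g,\qquad L=gq,\qquad\varepsilon=\frac1{2q},\qquad b=\lceil\log_{4/3}(4\alpha)\rceil.$$

### 3.1 One coordinate

**Lemma 7.** There is a connected graph $\Gamma$ with $2^{O(g)}$ vertices such that, for each vertex $z$, there is a nonnegative matrix $T_z$ indexed by $V(\Gamma)$ with the following properties.

(i) $T_z(x,y)>0$ only if $y=x$, or $y$ is a neighbor of $x$ that is farther from $z$ than $x$ is.

(ii) $\sum_xT_z(x,y)=1$ for every $y$.

(iii) The row sum $\rho_z(x)=\sum_yT_z(x,y)$ equals $1+\varepsilon$ if $\operatorname{dist}_\Gamma(x,z)<L$, and is always at least $1-\varepsilon$.

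*Proof.* By Erdős and Sachs [ES63], for every $\gamma\ge3$ there is a connected cubic graph of girth at least $\gamma$ with $2^{O(\gamma)}$ vertices. Take $\gamma=2g+6$, and obtain $\Gamma$ by replacing each edge with a path of $q$ edges.

The girth of $\Gamma$ is at least $2(L+2q)+2$. So the ball of radius $L+2q$ about $z$ induces a tree, which we root at $z$. Every vertex of depth less than $L+2q$ has a child. It has at least two children if it is an original vertex of the cubic graph.

Define a flow down this tree. Set $\operatorname{in}(z)=0$ and
$$\operatorname{out}(x)=\begin{cases}\operatorname{in}(x)+\varepsilon&\text{if }x\text{ has depth less than }L,\\ \max\{\operatorname{in}(x)-\varepsilon,\,0\}&\text{otherwise.}\end{cases}$$
Split $\operatorname{out}(x)$ equally among the children of $x$. This defines their inflows.

A path down from the root splits into runs of at most $q$ vertices, where every run except possibly the last ends at an original vertex. Suppose a run is entered with flow at most $q\varepsilon$. Then every outflow along it is at most $2q\varepsilon=1$, and the next run is entered with flow at most $q\varepsilon$. By induction, all inflows and outflows are at most $1$.

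From depth $L$ onward, the flow drops by at least $\varepsilon$ per step until it vanishes. So outflows are zero from depth $L+2q-1$ on. Set $\operatorname{in}=\operatorname{out}=0$ outside the ball.

Let $T_z(x,y)$ be the flow from $x$ to $y$ when $y$ is a child of $x$. Let $T_z(x,x)=1-\operatorname{in}(x)$, and let all other entries be zero. Then (i) and (ii) hold, and $\rho_z(x)=1+\operatorname{out}(x)-\operatorname{in}(x)$ gives (iii). ∎

### 3.2 The network

Let $I=[b]\times[8q]$ be a set of *coordinates*, arranged in $b$ rows. Note that $\varepsilon|I|=4b$. Let $X=V(\Gamma)^I$ be the set of *positions*, with the metric
$$d_\infty(x,y)=\max_{i\in I}\operatorname{dist}_\Gamma(x_i,y_i).$$

A *label* is a subset of $I$ with exactly one coordinate in each row. Form the rooted tree whose nodes are the sequences of at most $q$ labels. The root is the empty sequence $\varnothing$, and the parent of a sequence is obtained by deleting its last label.

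For a node $\nu$, let $F(\nu)$ be the union of its labels. These coordinates are *frozen* at $\nu$. We have $|F(\nu)|\le qb=|I|/8$.

The network has a vertex $(\nu,x)$ for each node $\nu$ and each $x\in X$, with the following connections.

- **Vertical edges.** For $\nu\ne\varnothing$, an edge $e(\nu,x)$ joins $(\nu,x)$ to $(\operatorname{parent}(\nu),x)$.
- **Horizontal paths.** If $d_\infty(x,y)=1$ and $x,y$ agree on $F(\nu)$, a path of $q$ edges with new internal vertices joins $(\nu,x)$ to $(\nu,y)$.

All capacities and lengths are $1$, and $h=3q$. Since $b=O(\log\alpha)$, the number of vertices is at most
$$2(8q)^{bq}\cdot q|X|^2=2^{O(bgq)}\le\alpha^{C_1gq}\tag{8}$$
for an absolute constant $C_1\ge1$.

For a leaf $\tau=(\lambda_1,\dots,\lambda_q)$ and $x\in X$, the *request* $[\tau,x]$ is the pair with source $(\tau,x)$ and destination $(\varnothing,x)$. These vertices are joined by a vertical path of $q\le h$ edges.

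Fix an $\alpha$-competitive oblivious routing. By loop erasure, we may assume that it uses simple paths.

Consider a route for $[\tau,x]$, and write $\tau^j=(\lambda_1,\dots,\lambda_j)$ for $1\le j\le q$. The only edges leaving the part of the network that lies over the subtree of $\tau^j$ are the edges $e(\tau^j,\cdot)$. Let $e(\tau^j,Y_j)$ be the first of these that the route crosses. These first crossings occur in the order $j=q,q-1,\dots,1$.

The coordinates in $\lambda_j$ are frozen throughout the subtree of $\tau^j$. Hence
$$(Y_j)_i=x_i\quad\text{for all }i\in\lambda_j.\tag{9}$$
The position changes only along horizontal paths. Each costs $q$ hops and moves the position by $1$ in $d_\infty$. Hence
$$\text{route length}\ \ge\ q\sum_{j=1}^{q-1}d_\infty(Y_{j+1},Y_j).\tag{10}$$

### 3.3 Two families of demands

Fix $1\le j<q$ and a node $\nu$ of depth $j$. For a leaf $\tau$ below $\nu$, let $r_\tau(x,z)$ be the probability that the route for $[\tau,x]$ has $Y_j=z$. That route uses the edge $e(\nu,z)$ with probability at least $r_\tau(x,z)$.

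Define the set of *near* coordinates
$$N(x,z)=\{i\in I:\operatorname{dist}_\Gamma(x_i,z_i)<L\}.$$

In the next two lemmas, $x\in X$ and the leaf $\tau$ below $\nu$ are uniform and independent, and $Y_j$ comes from a random route for $[\tau,x]$.

**Lemma 8.** $\Pr\big[\,|N(x,Y_j)|>\tfrac34|I|\,\big]\le\alpha\exp(-b)$.

*Proof.* We prove this for each fixed $\tau$. For $z\in X$, define
$$T(x,y)=\prod_{i\in F(\tau)}\mathbf 1[x_i=y_i]\prod_{i\notin F(\tau)}T_{z_i}(x_i,y_i),\qquad \rho(x,z)=\sum_yT(x,y)=\prod_{i\notin F(\tau)}\rho_{z_i}(x_i).$$
For all $x,y$, send $T(x,y)$ units along
$$(\tau,x)\to(\tau,y)\to(\varnothing,y)\to(\varnothing,x).$$
The middle segment is vertical. The outer segments are single horizontal paths, and are omitted if $x=y$. By Lemma 7(i), these horizontal paths exist whenever $T(x,y)>0$ and $x\ne y$. Each flow path has at most $3q=h$ hops.

This flow is feasible. By Lemma 7(ii), a vertical edge at position $y$ carries at most $\sum_xT(x,y)=1$. A horizontal path between $x$ and $y$ carries at most $T(x,y)+T(y,x)$. By (i), one of these two terms is zero, and by (ii), the other is at most $1$.

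The flow gives demand $\rho(x,z)$ to the request $[\tau,x]$. Competitiveness on the edge $e(\nu,z)$ therefore implies
$$\sum_x\rho(x,z)\,r_\tau(x,z)\le\alpha.$$
This holds for every $z$. Summing over $z$ and dividing by $|X|$ gives $\mathbb E\,\rho(x,Y_j)\le\alpha$.

Suppose that $|N(x,z)|>\frac34|I|$. Then at least $\frac58|I|$ unfrozen coordinates are near, and at most $\frac14|I|$ are not near. Since $\varepsilon\le1/8$, we have $\ln(1+\varepsilon)\ge0.9\varepsilon$ and $\ln(1-\varepsilon)\ge-1.2\varepsilon$. By Lemma 7(iii),
$$\ln\rho(x,z)\ge\varepsilon|I|\left(\tfrac58\cdot0.9-\tfrac14\cdot1.2\right)\ge\frac{\varepsilon|I|}4=b.$$
Markov's inequality completes the proof. ∎

**Lemma 9.** $\Pr\big[\,|N(x,Y_j)|\le\tfrac34|I|\ \text{ and }\ \lambda_{j+1}\subseteq N(x,Y_j)\,\big]\le\alpha(3/4)^b$.

*Proof.* Let $r^*(x,z)$ be the maximum of $r_\tau(x,z)$ over the leaves $\tau$ below $\nu$.

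Fix $z$. For each $x$, choose a leaf $\tau$ attaining this maximum, and give the request $[\tau,x]$ one unit of demand. The vertical paths of these requests have distinct positions, so they are edge-disjoint and form a feasible $h$-flow. Competitiveness on $e(\nu,z)$ gives $\sum_xr^*(x,z)\le\alpha$. Summing over $z$,
$$\frac1{|X|}\sum_{x,z}r^*(x,z)\le\alpha.\tag{11}$$

Now fix a set $N\subseteq I$ with $|N|\le\frac34|I|$. The label $\lambda_{j+1}$ is uniform, so $\Pr[\lambda_{j+1}\subseteq N]$ is the product of the densities of $N$ in the $b$ rows. By the AM–GM inequality, this is at most $(3/4)^b$.

The probability in the lemma equals
$$\frac1{|X|}\sum_{\substack{x,z\\|N(x,z)|\le3|I|/4}}\mathbb E_\tau\Big[r_\tau(x,z)\,\mathbf 1[\lambda_{j+1}\subseteq N(x,z)]\Big].$$
Bound $r_\tau$ by $r^*$, and apply the previous paragraph and (11). ∎

### 3.4 Proof of Theorem 2

By Lemmas 8 and 9 and the choice of $b$,
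$$\Pr[\lambda_{j+1}\subseteq N(x,Y_j)]\le2\alpha(3/4)^b\le\tfrac12.$$
So with probability at least $1/2$, some $i\in\lambda_{j+1}$ satisfies $\operatorname{dist}_\Gamma(x_i,(Y_j)_i)\ge L$. By (9), $(Y_{j+1})_i=x_i$, and hence $d_\infty(Y_{j+1},Y_j)\ge L$.

This holds for every node $\nu$ of depth $j$, so it holds for a uniformly random request. By (10), the expected route length of a uniformly random request is at least
$$\frac{q(q-1)L}{2}=h\cdot\frac{(q-1)gq}{6}\ge h\cdot\frac{gq^2}{8}.$$
Some fixed request does at least as badly as this average.

Given $n$ and $\alpha$, choose the largest $g$ with $C_1g2^g\le\kappa$. If $\kappa_0$ is large enough, then $g\ge2$. By (8), the network has at most $\alpha^\kappa=n$ vertices. Moreover, $gq=\Theta(\kappa)$ and $g\le\log_2\kappa$. Therefore
$$gq^2=\frac{(gq)^2}{g}=\Omega\!\left(\frac{\kappa^2}{\log\kappa}\right).\qquad∎$$

## References

- [A+06] J. Aspnes et al. Eight open problems in distributed computing. *Bulletin of the EATCS* 90, 2006.
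- [BL97] Y. Bartal and S. Leonardi. On-line routing in all-optical networks. ICALP 1997.
- [ES63] P. Erdős and H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. *Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg* 12, 1963.
- [F21] A. Filtser. Hop-constrained metric embeddings and their applications. FOCS 2021; arXiv:2106.14969.
- [FRT04] J. Fakcharoenphol, S. Rao and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *JCSS* 69, 2004.
- [GHZ21] M. Ghaffari, B. Haeupler and G. Zuzic. Hop-constrained oblivious routing. STOC 2021; arXiv:2011.10446.
- [HHZ21] B. Haeupler, D. E. Hershkowitz and G. Zuzic. Tree embeddings for hop-constrained network design. STOC 2021; arXiv:2011.06112.
- [HRG22] B. Haeupler, H. Räcke and M. Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. STOC 2022.
- [LMR94] F. T. Leighton, B. Maggs and S. Rao. Packet routing and job-shop scheduling in O(congestion + dilation) steps. *Combinatorica* 14, 1994.
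- [MMVW97] B. Maggs, F. Meyer auf der Heide, B. Vöcking and M. Westermann. Exploiting locality for data management in systems of limited bandwidth. FOCS 1997.
- [MN07] M. Mendel and A. Naor. Ramsey partitions and proximity data structures. *JEMS* 9, 2007.
- [MPX13] G. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
- [R08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [RGHZL22] V. Rozhoň, C. Grunau, B. Haeupler, G. Zuzic and J. Li. Undirected (1+ε)-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. STOC 2022.
- [TwB26] Trees with benefits: stochastic hop-constrained Ramsey-type embeddings with logarithmic expected distortion. arXiv:2612.11460, December 2026.
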